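\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{The strong Liouville property of singular random walks \\ on Lie groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random walks on a connected Lie group of polynomial growth. The step distribution has moments of all orders and may be singular, for instance finitely supported. We prove that the harmonic functions of a given polynomial growth form a finite dimensional space. When the walk is symmetric, we prove that Haar measure is, up to a factor, its only stationary Radon measure. No density, spectral gap or Diophantine condition is needed.
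\end{abstract}

\section{Introduction}

On a group of polynomial volume growth, one expects harmonic functions to be as scarce as they are on Euclidean space. On abelian groups, Deny \cite{deny} described the positive solutions of the convolution equation $\nu*\mu=\nu$ with no regularity assumption on $\mu$. His description was extended to discrete nilpotent groups by Margulis \cite{margulis}, and to nilpotent Lie groups, for measures with a density, by Conze and Guivarc'h \cite{CG}. For general groups of polynomial growth, the reference result is the following \emph{strong Liouville theorem}.

\begin{theo}[Hebisch and Saloff-Coste \cite{HS}]
Let $G$ be a connected Lie group of polynomial growth. Let $\mu$ be a symmetric probability measure on $G$ with a bounded, compactly supported density that is bounded below near the identity. Then every non-negative $\mu$-harmonic function is constant.
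\end{theo}

For measures with a density it is also known that the harmonic functions of a given polynomial growth form a finite dimensional space, see Alexopoulos \cite{alex} and Perl and Yadin \cite{PY}. This parallels the theorems of Colding and Minicozzi \cite{CM} and of Kleiner \cite{kleiner}. The proofs rest on Harnack or Poincar\'e inequalities. They do not apply to singular walks, such as the products of finitely many random isometries studied by Kazhdan \cite{kazhdan} and Guivarc'h \cite{gui76}.

Much less is known in the singular case. Guivarc'h \cite{gui73} showed that \emph{bounded} harmonic functions on nilpotent groups are constant under a moment condition. Local limit theorems give precise information for two families, the isometries of Euclidean space (Varj\'u \cite{varju}) and the nilpotent groups (B\'enard and Breuillard \cite{BB}). On the other hand, B\'enard and Frisch \cite{BF} recently found symmetric walks on nilpotent Lie groups that have non-constant bounded harmonic functions. So the density assumption cannot simply be dropped. To our knowledge, it has remained open whether the two theorems above hold for singular walks on groups of polynomial growth, even finitely supported ones. We show that they do.

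\begin{theo}[Theorems \ref{the.finite} and \ref{the.liouville} below]
Let $G$ be a connected Lie group of polynomial growth. Let $\mu$ be a probability measure on $G$ with moments of all orders, whose support generates a dense subgroup. For each $k$, the $\mu$-harmonic functions of growth $O(|x|^k)$ form a finite dimensional space of analytic functions. If $\mu$ is symmetric, every Radon measure $\nu\geq 0$ with $\nu*\mu=\nu$ is a multiple of Haar measure.
\end{theo}

The main obstacle is that a harmonic function has no a priori regularity. It can be smoothed on the left, but the walk moves on the right, and at distance $r$ from the identity the smoothing only controls scales that are negative powers of $r$. No spectral gap is available at these scales. The support may also generate a free group, so there may be no relations to exploit.

\medskip
Our strategy shares its outline with the \emph{d\'evissage} that Angst \cite{angst} introduced to compute the Poisson boundary of a relativistic diffusion, and that Angst and Tardif \cite{AT} developed further. One singles out a group $V$ of translations commuting with the dynamics, regularizes by convolution along $V$, and reduces the problem to the quotient process. In \cite{angst}, the dependence on $V$ is carried by an almost sure limit and is controlled by hypoellipticity. Neither is available here. We show that, for a suitable normal subgroup $V$, the walk erases oscillations along $V$ faster than any power of time. Harmonic functions of polynomial growth are then polynomial along $V$, and we can argue by induction on the dimension. A second induction gives a lower bound on hitting probabilities, which shows that positive harmonic functions grow polynomially.

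The estimates borrow three ideas. The Solovay--Kitaev commutator iteration \cite{DN} handles non-solvable groups; estimates of this kind already play a central role in \cite{varju}. For solvable groups we use a finite version of the arguments of Thue and Pisot on linear recurrences close to integers \cite{salem}. Finally, we select a time at which the walk is almost invariant from the slow decay of a norm, as is done with entropy in \cite{EK}.

\medskip
Section \ref{sec.background} fixes the setting and recalls some structure theory. The results are stated in Section \ref{sec.results} and proved in Section \ref{sec.proofs}.

\section{Geometric and probabilistic background}\label{sec.background}

Let $G$ be a connected Lie group with Lie algebra $\mathfrak g$, Haar measure $m$, and a left-invariant Riemannian metric. We write $|g|$ for the distance from $g$ to the identity $e$, and $B_r=\{|g|\leq r\}$. Thus $|g^{-1}|=|g|$, $|gh|\leq|g|+|h|$ and $|ghg^{-1}|\leq\|\Ad g\|\,|h|$. Let $\mu$ be a Borel probability measure on $G$, with convolution powers $\mu^n$ and image $\check\mu$ under inversion. The following is assumed throughout.

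\begin{hyp}\label{hyp}\noindent
\begin{enumerate}
\item The group $G$ has polynomial growth: $m(B_r)\leq Cr^C$ for $r\geq1$.
\item The measure $\mu$ is adapted: its support generates a dense subgroup of $G$.
\item For every $p\geq1$, we have $\int|g|^p\,d\mu(g)<\infty$.
\end{enumerate}
\end{hyp}

The letters $C$ and $c$ denote positive constants that may change from line to line. By Minkowski's inequality,
\begin{equation}\label{eqn.moment}
\int(1+|g|)^p\,d\mu^n(g)\leq C_p(1+n)^p .
\end{equation}

\begin{rmk}\label{rem.structure}
We use the following classical facts.
\begin{enumerate}[(a)]
\item A connected Lie group has polynomial growth if and only if all eigenvalues of all $\Ad g$ have modulus one \cite{gui73,jenkins}. Such a group is unimodular, and its quotients and covers also have polynomial growth. On each irreducible subquotient of $\mathfrak g$, the group $\Ad G$ preserves a Euclidean norm. Consequently $\|\Ad g\|\leq C(1+|g|)^C$.
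\item If $G$ is simply connected, the connected subgroup attached to an ideal of $\mathfrak g$ is closed and simply connected, and the quotient is simply connected. The commutator group of two such subgroups is the subgroup attached to the bracket of the two ideals \cite{hoch}.
\item If such a subgroup $V$ is abelian, we identify it with its Lie algebra and call it a vector group. Then $|v|\leq C\|v\|$ and $\|v\|\leq C(1+|v|)^C$ on $V$. The second bound is the usual estimate of exponential coordinates in the nilshadow of the radical \cite{gui73,breuillard}.
\end{enumerate}
\end{rmk}

A function $h$ is \emph{harmonic} if $h(x)=\int h(xg)\,d\mu(g)$ for all $x$. A Radon measure $\nu$ is harmonic if $\nu*\check\mu=\nu$. In that case, for $\rho\in C_c(G)$, the function
\[
\rho*\nu(x)=\int\rho(xy^{-1})\,d\nu(y)
\]
is continuous and harmonic. As $\rho$ runs through an approximate identity, $(\rho*\nu)\,m$ converges vaguely to $\nu$. For an integer $k\geq 0$, we let $\Ha^k(G,\mu)$ be the space of continuous harmonic functions that are $O((1+|x|)^k)$.

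The left and right translations $L_gf(x)=f(g^{-1}x)$ and $R_gf(x)=f(xg)$ are commuting unitary representations on $L^2(G)$. If the starting point of the right random walk has density $f$, its position at time $n$ has density $f*\mu^n=\int R_{g^{-1}}f\,d\mu^n(g)$. For $f\in L^2(G)$ we set
\[
N_f(g):=\|R_gf-f\|_2,\qquad \En(f):=\int N_f(g)^2\,d\mu(g),\qquad \Lip(f):=\sup_{g\neq e}\frac{N_f(g)}{|g|}.
\]
The function $N_f$ is continuous, subadditive and invariant under inversion.

\begin{rmk}\label{rem.cover}
To study harmonic functions, we may assume that $G$ is simply connected and that $\mu(\{e\})\geq1/2$. Indeed, let $\widetilde G\to G$ be the universal cover. Its kernel $Z$ is finitely generated. Lift $\mu$ to a measure $\mu'$ by a Borel section that increases $|\cdot|$ by at most one, and symmetrize $\mu'$ if $\mu$ is symmetric. Let $\zeta$ be uniform on a finite symmetric generating set of $Z$. Then $\frac12\delta_e+\frac14\zeta+\frac14\mu'$ satisfies Hypothesis \ref{hyp}, and $\mu$-harmonic functions lift to harmonic functions for this measure. All these assumptions pass to quotients by connected normal subgroups.
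\end{rmk}

\section{Statement of the results}\label{sec.results}

In Sections \ref{sec.reduc} and \ref{sec.asymp}, the group $G$ is simply connected and non-trivial, and $\mu(\{e\})\geq 1/2$.

\subsection{Reduction of the dimension}\label{sec.reduc}

The first step is to find the subgroup along which the reduction is performed. For a vector group $V$ we denote by $V_1$ its closed unit ball, and for a compact group $V$ we set $V_1=V$.

\begin{prop}\label{pro.reduc}
There is a non-trivial connected normal subgroup $V$, depending only on $G$, which is a vector group or is compact, and which has the following property. For all $K,\delta>0$ there is a constant $C$ such that, whenever $0<\eps<1$ and
\begin{equation}\label{eqn.almost}
\|f\|_2=1,\qquad \En(f)\leq\eps^2,\qquad \Lip(f)\leq\eps^{-K},
\end{equation}
the set $\Sigma=\{v\in V_1:\ \|L_vf-f\|_2\leq C\eps^{1/5}\}$ is $\delta$-dense in $V_1$. If $V$ is compact, then $\Sigma=V$.
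\end{prop}

The hypothesis is about right translations and the conclusion about left ones. Note also that the exponent $K$ is arbitrary.

\subsection{Asymptotics of the random walk}\label{sec.asymp}

Fix such a subgroup $V$. We call a function $f$ \emph{oscillating} if, for some $\psi\in C_c^\infty(G)$,
\[
f=\int_V\varphi(v)\,L_v\psi\,dv\quad(V\text{ a vector group}),\qquad\quad f=\psi-\int_VL_v\psi\,dv\quad(V\text{ compact}).
\]
In the first formula, the Fourier transform $\widehat\varphi$ is smooth and has compact support not containing $0$. In the second, $dv$ is the Haar probability measure.

\begin{thm}\label{the.asymp}\noindent
\begin{enumerate}
\item If $f$ is oscillating, then $\|f*\mu^n\|_2=O(n^{-B})$ for every $B>0$.
\item Suppose that $\mu$ is symmetric. There are a compact set $U\subset G$ and a constant $C$ such that, for every $x\in G$,
\[
\mu^n(Ux)\geq(2+|x|)^{-C}\quad\text{for some integer } 0\leq n\leq(2+|x|)^C .
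\]
\end{enumerate}
\end{thm}

\subsection{Harmonic functions of the random walk}

We now assume only Hypothesis \ref{hyp}. The first result does not require symmetry.

\begin{thm}\label{the.finite}
For every $k$, the space $\Ha^k(G,\mu)$ has finite dimension, bounded in terms of $G$ and $k$ only, and its elements are real analytic. Every signed harmonic measure $\nu$ with $|\nu|(B_r)=O(r^k)$ has a density in $\Ha^k(G,\mu)$.
\end{thm}

\begin{thm}\label{the.liouville}
If $\mu$ is symmetric, every non-negative harmonic Radon measure is a multiple of $m$. In particular, every non-negative continuous harmonic function is constant.
\end{thm}

\begin{cor}\label{cor.stiff}
Suppose that $\mu$ is symmetric and that $G$ acts continuously on a locally compact second countable space. Then every Radon measure $\lambda\geq0$ on this space with $\mu*\lambda=\lambda$ is $G$-invariant.
\end{cor}

For example, take finitely many isometries generating a dense subgroup of $SO(d)\ltimes\R^d$, and let $\mu$ be uniform on them and their inverses. Then the only stationary Radon measures on $\R^d$ are the multiples of Lebesgue measure.

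\begin{rmk}
None of the assumptions of growth, symmetry and moments can be omitted from Theorem \ref{the.liouville}. Connected Lie groups of exponential growth carry non-constant positive harmonic functions for symmetric, compactly supported, continuous densities \cite{BE}. Walks with a drift on $\R$ can have harmonic exponentials. Without moments, the theorem fails on every connected nilpotent Lie group of step at least four \cite{BF}. We do not determine the optimal moment condition, and we do not know whether symmetry can be weakened to centering.
\end{rmk}

\section{Proofs of the results}\label{sec.proofs}

Sections \ref{sec.proofreduc} and \ref{sec.proofasymp} contain the proofs of Proposition \ref{pro.reduc} and Theorem \ref{the.asymp}. The statements about harmonic functions are deduced in Section \ref{sec.proofharm}.

\subsection{Reduction of the dimension}\label{sec.proofreduc}

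Let $f$ satisfy (\ref{eqn.almost}) and write $N=N_f$. Constants may depend on $G,\mu,K,\delta$, but not on $f$ or $\eps$. Since $N\leq2$, we may assume that $\eps$ is small.

Call a subgroup \emph{verbal} if it is $G$ itself or the commutator group $[H_1,H_2]$ of two verbal subgroups. Verbal subgroups are closed, connected and normal, by Remark \ref{rem.structure}(b).

\begin{lem}\label{lem.select}
Let $H$ be verbal and let $O$ be a non-empty open subset of $H$. There is a constant $C_O$ such that $O$ contains an element $g$ with $N(g)\leq C_O\,\eps$.
\end{lem}

\begin{proof}
Suppose first that $H=G$, and let $\mu_s=(\mu+\check\mu)/2$. Since $\mu$ is adapted, $\mu_s^n(O)>0$ for some $n$. Subadditivity gives $\int N^2\,d\mu_s^n\leq n^2\eps^2$, and the claim follows.

Now let $H=[H_1,H_2]$. Write a point of $O$ as a product of commutators of elements of $H_1$ and $H_2$. The product stays in $O$ when these elements vary in small open subsets of $H_1$ and $H_2$. We conclude by induction and subadditivity.
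\end{proof}

The element $g$ depends on $f$. This is harmless, and it allows $\mu$ to be non-atomic.

\subsubsection{Non-solvable groups}

If $G$ is not solvable, its derived series stabilizes at a non-trivial verbal subgroup $P$, whose Lie algebra satisfies $\mathfrak p=[\mathfrak p,\mathfrak p]$.

\begin{lem}\label{lem.SK}
On each compact subset of $P$ we have $N\leq C\eps^{1/5}$.
\end{lem}

\begin{proof}
Let $d_P$ be the induced Riemannian distance on $P$, let $d=\dim P$, and set
\[
M(t):=\sup_{d_P(e,g)\leq1}\ \min\{N(\gamma):\ \gamma\in P,\ d_P(g,\gamma)\leq t\}.
\]
For each fixed $t_0>0$, Lemma \ref{lem.select} and compactness give $M(t_0)\leq C\eps$.

Let $t$ be small and $d_P(e,g)\leq 1$. Choose $\gamma$ within distance $t$ of $g$ with $N(\gamma)\leq M(t)$, and write $\gamma^{-1}g=\exp X$ with $\|X\|\leq Ct$. Since $\mathfrak p$ has a basis made of brackets,
\[
X=\sum_{i=1}^d[Y_i,Z_i],\qquad Y_i,Z_i\in\mathfrak p,\qquad \|Y_i\|,\|Z_i\|\leq C\sqrt t .
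\]
Choose $y_i,z_i\in P$ within distance $t$ of $\exp Y_i,\exp Z_i$, with $N(y_i),N(z_i)\leq M(t)$. By the Campbell--Hausdorff formula,
\[
\prod_{i=1}^d y_iz_iy_i^{-1}z_i^{-1}=\exp\big(X+O(t^{3/2})\big).
\]
Hence $M(t^{4/3})\leq(4d+1)M(t)$ for all $t\leq t_0$, if $t_0$ is small enough. Iterating, we get $M(t)\leq C\eps\log^C(1/t)$.

Take $t=\eps^{K+1}$. On the unit ball of $P$,
\[
N\leq M(t)+t\Lip(f)\leq C\eps\log^C(1/\eps).
\]
Subadditivity extends the bound to compact sets.
\end{proof}

In this case we let $V$ be the subgroup attached to a minimal ideal of $\mathfrak g$ contained in $\mathfrak p$. By Remark \ref{rem.structure}(a), $\Ad G$ preserves a Euclidean norm on this ideal. The ideal is abelian or semisimple, so $V$ is a vector group or is compact.

\subsubsection{Solvable groups}

Suppose that $G$ is solvable. If $G$ is abelian, let $A=G$. Otherwise, let $A$ be the last non-trivial term of the lower central series of the nilpotent group $[G,G]$. In both cases $A$ is a verbal vector group, on which $G$ acts through $G/[G,G]$. Consider the decreasing sequence
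\[
A\supset[G,A]\supset[G,[G,A]]\supset\cdots
\]

If it reaches $\{e\}$, let $V$ be its last non-trivial term. Then $V$ is verbal and central, so $\|L_vf-f\|_2=N(v)$ for $v\in V$. Apply Lemma \ref{lem.select} to finitely many open subsets of $V_1$ of diameter less than $\delta/2$ whose union is $\delta/2$-dense. This proves Proposition \ref{pro.reduc} in this case.

Otherwise, replace $A$ by the term at which the sequence stabilizes, so that $[G,A]=A\neq\{e\}$. The eigenvalues of $\Ad g$ on $A$ are then given by finitely many \emph{non-trivial} continuous characters $\lambda:G\to\mathbb S^1$. The action need not be semisimple, and this is why we need the following arithmetic lemma.

\begin{lem}\label{lem.pisot}
Given $d\geq1$ and $K'>0$, there is an integer $q\geq1$ with the following property. Let $\mathcal M$ be a compact set of real $d\times d$ matrices whose eigenvalues have modulus one and are not $q$-th roots of unity. Then there is a constant $C$ such that, if $L\geq C$, $M\in\mathcal M$, $\|a\|\leq1$, $\|\eta\|\leq L^{K'}$ and
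\[
\dist\big(\langle\eta,M^ka\rangle,\Z\big)\leq1/L\quad\text{for all integers }0\leq k\leq L,
\]
then $|\langle\eta,a\rangle|\leq C/L$.
\end{lem}

\begin{proof}
Set $K_1=K'+d+1$ and fix an integer $D\geq2d^2(K_1+2)$. Let $q$ be a common multiple of the orders of all roots of unity of degree at most $D$. Throughout, $L$ is large in terms of $\mathcal M$ and $K'$.

Let $n_k$ be the integer nearest to $\langle\eta,M^ka\rangle$. We have $\|M^k\|\leq C(1+k)^d$ uniformly on $\mathcal M$. So $\|\eta\|\,\|M^k\|$ and $|n_k|$ are at most $L^{K_1}$ for $0\leq k\leq L$.

\smallskip
\emph{The integers $n_k$ satisfy a recurrence.} There are at least $L^{(D+1)/2}$ polynomials of degree at most $D$ with integer coefficients in $[0,\sqrt L]$. Their values at $M$ lie in a ball of radius $C\sqrt L$ in a space of dimension $d^2$. By the pigeonhole principle, there is a non-zero integer polynomial $p=\sum_j p_jT^j$, of degree $s\leq D$, with
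\[
|p_j|\leq\sqrt L,\qquad \|p(M)\|\leq L^{-K_1-1}.
\]
For $0\leq k\leq L-D$, the integer $\sum_jp_jn_{k+j}$ has modulus at most $L^{-1}+(D+1)L^{-1/2}<1$, so it vanishes. If $s=0$, then $n_0=0$ and we are done. Otherwise the vectors $w_k=(n_k,\dots,n_{k+s-1})\in\Z^s$ satisfy $w_{k+1}=Sw_k$ for $k\leq L/2$, where $S$ is a rational matrix. We may assume $w_0\neq0$.

\smallskip
\emph{The recurrence is cyclotomic.} Let $r\leq s$ be maximal such that $w_0,\dots,w_{r-1}$ are linearly independent, and let $E$ be their real span. It is $S$-invariant. For $r-1\leq j\leq L/2$, the group $\Lambda_j$ generated by $w_0,\dots,w_j$ is a lattice in $E$, of covolume between $1$ and $(\sqrt s\,L^{K_1})^r$. Each strict inclusion $\Lambda_j\subset\Lambda_{j+1}$ divides the covolume by at least two. Hence $\Lambda_{j+1}=\Lambda_j$ for some $j=O(\log L)$, and then $S\Lambda_j\subset\Lambda_j$. So the characteristic polynomial $\chi$ of $S|_E$ has integer coefficients.

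For $k=\lfloor L/4\rfloor$, the map $S^k$ sends the basis $w_0,\dots,w_{r-1}$ to vectors of norm at most $\sqrt s\,L^{K_1}$. The basis vectors obey the same bound, and their Gram determinant is at least one. Cramer's rule gives $\|S^k|_E\|\leq L^C$. The roots of $\chi$ therefore have modulus at most $1+O(L^{-1}\log L)$.

Only finitely many monic integer polynomials of degree at most $D$ have all their roots in the disc of radius $2$. So, for $L$ large, the roots of $\chi$ lie in the closed unit disc. By Kronecker's theorem, each of them is zero or a root of unity. Thus $\chi$ divides
\[
Q(T):=T^D(T^q-1)^D .
\]

\smallskip
\emph{Conclusion.} For $0\leq k<d$ we have $Q(S)w_k=0$, and hence $|\langle\eta,M^kQ(M)a\rangle|\leq2^D/L$. The matrix $Q(M)$ is invertible. By the Cayley--Hamilton theorem, its inverse is a polynomial in $M$ of degree less than $d$, with coefficients bounded on $\mathcal M$. The result follows.
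\end{proof}

\begin{lem}\label{lem.solv}
On each compact subset of $A$ we have $N\leq C\eps^{1/5}$.
\end{lem}

\begin{proof}
Let $d=\dim A$, and let $q$ be given by Lemma \ref{lem.pisot} for $K'=5(K+1)$. Since $G$ is connected and each character $\lambda$ is non-trivial, the sets $\{\lambda^q=1\}$ are closed and nowhere dense. Fix a non-empty open set $O\subset G$ whose closure is compact and avoids them.

By Lemma \ref{lem.select}, we can choose $g\in O$, and $a_1,\dots,a_d$ in the unit ball of $A$ and close to a fixed basis, so that
\[
N(g)\leq C\eps,\qquad N(a_i)\leq C\eps,\qquad \|\eta\|\leq C\max_i|\langle\eta,a_i\rangle|\quad\text{for all }\eta .
\]
Let $M=\Ad g|_A$. Then $N(M^ka_i)=N(g^ka_ig^{-k})\leq C(1+k)\eps$.

By Bochner's theorem, there is a probability measure $\sigma$ on $\R^d$ such that
\begin{equation}\label{eqn.spectral}
N(a)^2=\int\big|e^{2\pi i\langle\eta,a\rangle}-1\big|^2\,d\sigma(\eta),\qquad a\in A .
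\end{equation}
Letting $a\to0$ gives $\int\|\eta\|^2d\sigma\leq C\Lip(f)^2$. Put $L=\eps^{-1/5}$, so that $L^{K'}=\eps^{-K-1}$. Chebyshev's inequality yields
\[
\sigma\big(\|\eta\|>L^{K'}\big)\leq C\eps^2,\qquad
\sigma\big(\dist(\langle\eta,M^ka_i\rangle,\Z)>1/L\big)\leq CL^4\eps^2\quad(0\leq k\leq L).
\]
The union of these sets, over all $i$ and $k$, has measure at most $CL^5\eps^2=C\eps$. Outside it, Lemma \ref{lem.pisot} gives $\|\eta\|\leq C/L$. By (\ref{eqn.spectral}), $N(a)^2\leq C(L^{-2}+\eps)$ for $a$ in a compact set.
\end{proof}

In this case we let $V$ be the subgroup attached to a minimal ideal of $\mathfrak g$ contained in the Lie algebra of $A$. It is a vector group, on which $\Ad G$ preserves a Euclidean norm.

\subsubsection{From right to left translations}

\begin{proof}[End of the proof of Proposition \ref{pro.reduc}]
In the two remaining cases, Lemmas \ref{lem.SK} and \ref{lem.solv} give $N\leq C\eps^{1/5}$ on compact subsets of $V$. We take $V_1$ to be the unit ball of the invariant norm when $V$ is a vector group. Put $V_2=V_1V_1$. Conjugation by any $x\in G$ preserves $V_2$ and the Haar measure of $V$. Since $f(xv)=f((xvx^{-1})x)$, Fubini's theorem gives
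\[
\int_{V_2}\|L_vf-f\|_2^2\,dv=\int_{V_2}N(v)^2\,dv\leq C\eps^{2/5}.
\]
For $v,w\in V_1$ we have $\|L_vf-f\|_2\leq\|L_{vw}f-f\|_2+\|L_wf-f\|_2$. Averaging over $w\in V_1$, we find $\|L_vf-f\|_2\leq C\eps^{1/5}$ for every $v\in V_1$.
\end{proof}

\subsection{Asymptotic behavior of the random walk}\label{sec.proofasymp}

Both parts of Theorem \ref{the.asymp} come from the next lemma.

\begin{lem}\label{lem.time}
Let $B,\delta>0$. There is a constant $C$ such that the following holds for $n\geq C$. Suppose that
\[
\|f\|_2\leq n^B,\qquad\Lip(f)\leq n^B,\qquad\|f*\mu^n\|_2\geq n^{-B}.
\]
Then there is $j<n$ such that $f_j=f*\mu^j$ satisfies $\|f_j\|_2\geq n^{-B}$ and
\[
\|L_vf_j-f_j\|_2\leq Cn^{-1/15}\|f_j\|_2
\]
for all $v$ in a $\delta$-dense subset of $V_1$, and for all $v\in V$ if $V$ is compact.
\end{lem}

\begin{proof}
Since $\mu(\{e\})\geq1/2$,
\[
\|f_{j+1}\|_2^2=\|f_j\|_2^2-\frac12\iint\|R_{g^{-1}}f_j-R_{h^{-1}}f_j\|_2^2\,d\mu(g)\,d\mu(h)\leq\|f_j\|_2^2-\frac12\En(f_j).
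\]
So the norms decrease, and $\sum_{j<n}\En(f_j)/\|f_j\|_2^2\leq8B\log n$. For large $n$, some $j<n$ therefore satisfies $\En(f_j)\leq n^{-2/3}\|f_j\|_2^2$.

Next, $N_{R_{g^{-1}}f}(u)=N_f(gug^{-1})$, so $\Lip(R_{g^{-1}}f)\leq\|\Ad g\|\Lip(f)$. By Remark \ref{rem.structure}(a) and (\ref{eqn.moment}), we get $\Lip(f_j)\leq n^C\Lip(f)$. Thus $f_j/\|f_j\|_2$ satisfies (\ref{eqn.almost}) with $\eps=n^{-1/3}$ and an exponent $K$ independent of $n$. It remains to apply Proposition \ref{pro.reduc}.
\end{proof}

\subsubsection{Decay of the oscillations along the fibers}

\begin{proof}[Proof of the first point of Theorem \ref{the.asymp}]
An oscillating function $f$ has finite $\|f\|_2$ and $\Lip(f)$, because left and right translations commute.

Suppose that $V$ is a vector group. The spectral measures of all the $f_j=f*\mu^j$ under $L|_V$ are carried by one compact set not containing $0$. Hence, uniformly in $j$,
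\[
\int_{V_1}\|L_vf_j-f_j\|_2^2\,dv\geq c\|f_j\|_2^2,\qquad\|L_vf_j-L_{v'}f_j\|_2\leq C\|v-v'\|\,\|f_j\|_2 .
\]
For $\delta$ small, every $\delta$-dense subset of $V_1$ thus contains a point $v$ with $\|L_vf_j-f_j\|_2\geq c\|f_j\|_2$. If $V$ is compact, then $\int_VL_vf_j\,dv=0$, so some $v\in V$ satisfies $\|L_vf_j-f_j\|_2\geq\|f_j\|_2$.

In both cases, Lemma \ref{lem.time} shows that $\|f*\mu^n\|_2\geq n^{-B}$ is impossible for large $n$.
\end{proof}

\subsubsection{A lower bound on hitting probabilities}

In this paragraph $\mu$ is symmetric. We first treat targets lying in $V$.

\begin{lem}\label{lem.fiber}
There are a compact set $U_1\subset G$ and a constant $C$ such that, for every $w\in V$, we have $\mu^n(U_1w)\geq(2+|w|)^{-C}$ for some $0\leq n\leq(2+|w|)^C$.
\end{lem}

\begin{proof}
If $V$ is compact, take $U_1=V$ and $n=0$. Suppose that $V$ is a vector group. Let $n=\lceil C_0(2+\|w\|)^{15}\rceil$, where $C_0$ is a large constant. Choose a smooth probability density $\psi$ supported in $B_{1/n}$, with $\|\psi\|_2$ and $\Lip(\psi)$ at most $n^B$, where $B$ is a fixed constant. By (\ref{eqn.moment}), at least half of the mass of $\psi*\mu^n$ lies in $B_{Cn}$. The Cauchy--Schwarz inequality and polynomial growth give $\|\psi*\mu^n\|_2\geq n^{-B}$, after increasing $B$.

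Apply Lemma \ref{lem.time} with $\delta=1/4$. We obtain $j<n$, the function $f=\psi*\mu^j$, and a $1/4$-dense set $\Sigma\subset V_1$. The norm of any vector outside $V_1$ can be reduced by at least $3/4$ by subtracting an element of $\Sigma$. So there is $w'\in V$ with $\|w-w'\|\leq1$ which is a sum of at most $2\|w\|$ elements of $\Sigma$. If $C_0$ is large enough,
\[
\|L_{w'}f-f\|_2\leq C\|w\|\,n^{-1/15}\|f\|_2\leq\|f\|_2 .
\]
Since $\mu$ is symmetric, it follows that
\[
\tfrac12n^{-2B}\leq\tfrac12\|f\|_2^2\leq\langle L_{w'}f,f\rangle=\int\langle L_{w'}\psi,R_{g^{-1}}\psi\rangle\,d\mu^{2j}(g).
\]
The integrand is at most $n^{2B}$, and it vanishes unless $g\in B_{1/n}w'B_{1/n}$. As $V$ is abelian and normal, $\|\Ad w'\|\leq C(1+\|w'\|)\leq n$. Therefore $B_{1/n}w'B_{1/n}\subset B_2w'\subset B_2V_1w$. With $U_1=B_2V_1$ we obtain $\mu^{2j}(U_1w)\geq\frac12n^{-4B}$. Finally, $n\leq(2+|w|)^C$ by Remark \ref{rem.structure}(c).
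\end{proof}

\begin{proof}[Proof of the second point of Theorem \ref{the.asymp}]
We use induction on $\dim G$. The statement is obvious for the trivial group. Let $x\in G$ and $r=2+|x|$. The statement for $G/V$ provides a compact set $U_0\subset G$, independent of $x$, and an integer $n\leq r^C$ such that $\mu^n(U_0Vx)\geq r^{-C}$. By (\ref{eqn.moment}), for $C_1$ large the set
\[
\Omega:=U_0Vx\cap B_{r^{C_1}}
\]
still satisfies $\mu^n(\Omega)\geq r^{-C}$.

For $y=uvx\in\Omega$, with $u\in U_0$ and $v\in V$, put $w_y=uv^{-1}u^{-1}\in V$. Then $w_yy=ux$ and $|w_y|\leq r^C$. Hence $\|\Ad w_y\|\leq r^{C_2}$ for a constant $C_2$.

Let $t=r^{-C_2}$. Take a maximal family of points $y\in\Omega$ for which the sets $B_{t/2}\,y$ are disjoint. Comparing volumes shows that this family has at most $r^C$ elements. The corresponding sets $B_ty$ cover $\Omega$, so one of them satisfies $\mu^n(B_ty)\geq r^{-C}$.

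For this $y$, Lemma \ref{lem.fiber} gives $n'\leq r^C$ with $\mu^{n'}(U_1w_y)\geq r^{-C}$. Moreover,
\[
U_1w_y\cdot B_ty=U_1\,(w_yB_tw_y^{-1})\,w_yy\subset U_1B_1U_0\,x .
\]
Thus $\mu^{n'+n}(Ux)\geq r^{-C}$ with $U=U_1B_1U_0$.
\end{proof}

\subsection{Harmonic functions of the random walk}\label{sec.proofharm}

\subsubsection{Harmonic functions of polynomial growth}

Here is the reduction step for harmonic functions.

\begin{prop}\label{pro.devissage}
In the setting of Section \ref{sec.reduc}, let $h\in\Ha^k(G,\mu)$ and $x\in G$. The function $v\mapsto h(vx)$ is a polynomial of degree at most $k$ if $V$ is a vector group, and it is constant if $V$ is compact.
\end{prop}

\begin{proof}
Let $f$ be oscillating and $f_n=f*\mu^n$. The function $|f|$ has moments of all orders. By (\ref{eqn.moment}), we have $\int(1+|y|)^p|f_n(y)|\,dm(y)\leq C_pn^p$ for all $p$ and $n\geq1$. Harmonicity gives $\int hf\,dm=\int hf_n\,dm$. Splitting the last integral at $|y|=n^2$, we get
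\[
\Big|\int hf\,dm\Big|\leq\|h\|_{L^2(B_{n^2})}\|f_n\|_2+Cn^{-2(k+1)}\int(1+|y|)^{2k+1}|f_n(y)|\,dm(y)\leq Cn^C\|f_n\|_2+\frac Cn .
\]
By Theorem \ref{the.asymp}, the right-hand side tends to zero. So $\int hf\,dm=0$.

Now let the function $\psi$ in the definition of $f$ approach a Dirac mass at $x$. If $V$ is compact, we find $h(x)=\int_Vh(vx)\,dv$ for all $x$, so $h$ is $V$-invariant. If $V$ is a vector group, we find $\int_V\varphi(v)h(vx)\,dv=0$ whenever $\widehat\varphi$ is smooth with compact support not containing $0$. The function $v\mapsto h(vx)$ is $O((1+\|v\|)^k)$, and its Fourier transform is supported at the origin. It is therefore a polynomial of degree at most $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the.finite}]
For the bound on the dimension, Remark \ref{rem.cover} lets us assume that $G$ is simply connected and $\mu(\{e\})\geq1/2$. We use induction on $\dim G$, the trivial group being obvious. The space $\Ha^k(G,\mu)$ is invariant under left translations. Its subspace $F_0$ of $V$-invariant functions is identified with $\Ha^k(G/V,\bar\mu)$, where $\bar\mu$ is the image of $\mu$. By induction, $\dim F_0$ is bounded in terms of $G$ and $k$.

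If $V$ is compact, then $\Ha^k(G,\mu)=F_0$ by Proposition \ref{pro.devissage}. Otherwise, let $F_j$ be the subspace of functions of degree at most $j$ on every $V$-orbit. The same proposition gives $\Ha^k(G,\mu)=F_k$. Fix a basis $(v_i)$ of $V$. The finitely many operators
\[
(L_{v_{i_1}}-1)\cdots(L_{v_{i_j}}-1)
\]
map $F_j$ into $F_0$, and their common kernel in $F_j$ is $F_{j-1}$. Hence $\dim F_j/F_{j-1}\leq(\dim V)^j\dim F_0$, which proves the bound.

Return to a general $G$. Left translations define a continuous, hence analytic, representation of $G$ on the finite dimensional space $\Ha^k(G,\mu)$. Each element $h(g)=(L_{g^{-1}}h)(e)$ is a matrix coefficient, so it is analytic. Finally, if $\nu$ is harmonic with $|\nu|(B_r)=O(r^k)$, then every $\rho*\nu$ lies in $\Ha^k(G,\mu)$. A finite dimensional space of measures is vaguely closed, so $\nu$ has a density in this space.
\end{proof}

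\subsubsection{Positive harmonic functions}

\begin{proof}[Proof of Theorem \ref{the.liouville}]
It is enough to show that the functions $\rho*\nu$ are constant for $\rho\geq 0$. By Remark \ref{rem.cover}, we may therefore assume that $G$ is simply connected and $\mu(\{e\})\geq1/2$.

Let $U$ be given by Theorem \ref{the.asymp}, and put $W=B_1U^{-1}$. If $g\in Ux$, then $Wg\supset B_1x$. So every harmonic Radon measure $\nu\geq0$ satisfies
\[
\nu(W)=\int\nu(Wg)\,d\mu^n(g)\geq\mu^n(Ux)\,\nu(B_1x)
\]
for all $n$ and $x$. Theorem \ref{the.asymp} then gives $\nu(B_1x)\leq(2+|x|)^k\nu(W)$, for an integer $k$ independent of $\nu$. Thus every $\rho*\nu$ lies in $\Ha^k(G,\mu)$. As in the previous proof, $\nu$ has a density in this space.

The non-negative harmonic measures are therefore identified with a closed cone $\mathcal C$ in the finite dimensional space $\Ha^k(G,\mu)$. This cone contains no line, so it is generated by its extreme rays.

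We claim that these rays are linearly independent. Otherwise, a linear relation gives $h\leq h_1+\dots+h_l$, where $h$ and the $h_i$ are non-zero and lie on distinct extreme rays. The function $u_i=\min(h,h_i)$ is superharmonic. So $u_i*\mu^n$ decreases to a harmonic function $u_i^\infty$, which is dominated by both $h$ and $h_i$. This function agrees almost everywhere with an element of $\mathcal C$, which by extremality lies on both rays. Hence $u_i^\infty=0$ almost everywhere. But $h\leq\sum_iu_i$ implies $h=h*\mu^n\leq\sum_iu_i*\mu^n$ for all $n$. So $h=0$, a contradiction.

There are thus finitely many extreme rays. The connected group $G$ permutes them continuously by left translations, so it fixes each of them. If $h$ generates such a ray, then $h(gx)=\chi(g)h(x)$ for a homomorphism $\chi:G\to(0,\infty)$. Since $h$ grows polynomially, $\chi$ is trivial and $h$ is constant. Hence $\mathcal C$ consists of constants.
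\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.stiff}]
Let $\phi\geq0$ be continuous with compact support. The function $h(g)=\int\phi(gy)\,d\lambda(y)$ is finite, continuous and non-negative. It is harmonic because $\mu*\lambda=\lambda$. By Theorem \ref{the.liouville} it is constant, which means that $\lambda$ is $G$-invariant.
\end{proof}

\end{document}
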